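\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for blow-up in 2d cubic ZK]
{Soliton resolution for blow-up solutions\\ of the 2d cubic Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

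\subjclass[2020]{Primary: 35Q53, 35B44, 37K40, 35B60}
\keywords{Zakharov-Kuznetsov equation, mass-critical, blow-up, soliton resolution, unique continuation}

\begin{abstract}
We study the $L^2$-critical Zakharov-Kuznetsov equation $u_t+\partial_x(\Delta u+u^3)=0$, $(x,y)\in\R^2$. Its ground state is unstable by the work of Farah, Holmer and Roudenko \cite{FHR}, and blow-up has since been described for data close to the ground state. We treat arbitrary $H^1$ data, with no assumption on the mass, symmetry or decay. We prove that every solution which blows up, in finite or infinite time, splits along a sequence of times into finitely many decoupled solitary waves and a remainder whose gradient is of lower order. We also prove that no solution blows up at the self-similar rate. The main step is a rigidity theorem for non-radiating solutions whose scale and position may vary in an arbitrary way. Its proof combines monotonicity, quantitative differentiation of the path of the solution, analytic continuation along the dispersion relation, and Carleman estimates.
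\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The generalized Zakharov-Kuznetsov (ZK) equation $u_t+\partial_x(\Delta u+u^p)=0$ extends the generalized Korteweg-de Vries (gKdV) equation to several space dimensions. It originates, with $p=2$, in the theory of ion-acoustic waves in a magnetized plasma \cite{ZK}. This paper is about the cubic equation in the plane,
\begin{equation}\label{ZK}
\begin{cases}
u_t+\partial_x(\Delta u+u^3)=0,\qquad z=(x,y)\in\R^2,\\
u(0)=u_0\in H^1(\R^2),
\end{cases}
\end{equation}
with $u$ real-valued. The flow preserves the mass and the energy,
$$
M[u]=\int u^2,\qquad E[u]=\frac12\int|\nabla u|^2-\frac14\int u^4 .
$$
The equation is invariant under translations, the reflections $y\mapsto-y$ and $(t,z)\mapsto(-t,-z)$, and the scaling $u\mapsto\lam u(\lam^3t,\lam z)$. The scaling does not change the mass, so \eqref{ZK} is $L^2$-critical.

A \emph{solitary wave} is a solution $W(x-ct,y)$, where $c>0$ and
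\begin{equation}\label{ell}
-\Delta W+cW-W^3=0,\qquad 0\ne W\in H^1(\R^2).
\end{equation}
We use the same name for $W$. Solitary waves have zero energy. The ground state $Q$ is the positive radial solution with $c=1$, and there are also sign-changing solutions. By the sharp Gagliardo-Nirenberg inequality \cite{W83},
\begin{equation}\label{GN}
\int f^4\le 2\,\frac{M[f]}{M[Q]}\int|\nabla f|^2,
\end{equation}
solutions with $M[u]<M[Q]$ are global and bounded in $H^1$.

\begin{definition}[Blow-up]
A solution with maximal forward time of existence $T\le\infty$ \emph{blows up} if $\sup_{0\le t<T}\|\nabla u(t)\|_2=\infty$. This is always the case when $T<\infty$.
\end{definition}

Farah, Holmer and Roudenko \cite{FHR} showed that $Q$ is unstable. With Yang \cite{FHRY}, they then proved blow-up for solutions of negative energy and mass slightly above $M[Q]$. For data close to $Q$ which decay on the right, Chen, Lan and Yuan \cite{CLY} and Bozgan, Ghoul, Masmoudi and Yang \cite{BGMY} obtained finite time blow-up with profile $Q$ and found its rate. Other rates were constructed by Bozgan \cite{B}. These results perturb around $Q$, as does the theory of Martel and Merle \cite{MM00,MM02} for the critical gKdV equation, on which they are modeled. The computations of Klein, Roudenko and Stoilov \cite{KRS} suggest that singularities are made of solitary waves for general data as well.

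Our main result proves this along a sequence of times.

\begin{theorem}[Soliton resolution for blow-up solutions]\label{T:main}
Let $u$ be any solution of \eqref{ZK} that blows up. Then there exist $t_n\to T$, $\lam_n\to0$, solitary waves $W_1,\dots,W_J$ with $1\le J\le M[u]/M[Q]$, and points $z_n^j$ with $|z_n^j-z_n^k|/\lam_n\to\infty$ for $j\ne k$, such that
$$
u(t_n,z)=\sum_{j=1}^J\frac1{\lam_n}W_j\Big(\frac{z-z_n^j}{\lam_n}\Big)+r_n(z),
\qquad \frac{\|\nabla r_n\|_2}{\|\nabla u(t_n)\|_2}\longrightarrow0,
$$
and $M[r_n]\to M[u]-\sum_jM[W_j]$.
\end{theorem}

\begin{corollary}\label{C:Q}
If, in addition, $M[u]<2M[Q]$, then $J=1$ and one can take $W_1=\pm Q$.
\end{corollary}

When $T<\infty$, scaling gives $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1/3}$. In the course of the proof we show that this rate is never attained.

\begin{theorem}[No blow-up at the self-similar rate]\label{T:rate}
If $T<\infty$, then
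$$\limsup_{t\to T}\,(T-t)^{1/3}\|\nabla u(t)\|_2=\infty.$$
\end{theorem}

\begin{remark}
Theorem \ref{T:main} is sequential, like the resolution of Duyckaerts, Jia, Kenig and Merle \cite{DJKM} for the energy-critical wave equation, and it describes the smallest scale. We claim neither convergence for all $t\to T$ nor compactness of $r_n$ in $L^2$. For the critical gKdV equation with mass close to that of the ground state, the blow-up profile and the exclusion of the self-similar rate are due to Martel and Merle \cite{MM02}. For the critical Schr\"odinger equation, self-similar blow-up of large solutions was recently excluded by Kwak and Kwon \cite{KK}, who also use virial and Carleman estimates.
\end{remark}

We call a nonzero solution, on its maximal interval $(T_-,T_+)$, \emph{almost periodic} if for some $\lam(t)>0$ and $z(t)=(x(t),y(t))$ the set
\begin{equation}\label{orbit}
\{\lam(t)\,u(t,\lam(t)\,\cdot+z(t)):\ T_-<t<T_+\}
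\end{equation}
is bounded in $H^1$ and precompact in $L^2$. Theorem \ref{T:main} is deduced from the following rigidity statement.

\begin{theorem}[Rigidity]\label{T:rig}
If $u$ is almost periodic and $E[u]\le0$, then the $L^2$ closure of the set \eqref{orbit} contains a solitary wave.
\end{theorem}

The Liouville theorems of \cite{MM00,CMPS,FHRY} rest on the linearized operator around $Q$, and in the critical case they bound $\lam(t)$ by means of the conservation of $\int u\,dx$. Neither tool is available for a large solution, for which $\int u\,dx$ may vanish. We study instead the exponentially small tail of $u$. If $z(t)$ moves with nearly constant velocity for a long time, the absence of radiation forces the Fourier transform of the nonlinearity to be very small on the real dispersion surface. In two dimensions, the real waves can be joined to the decaying waves inside the complexified surface, except at time frequency zero. Hence the tail cannot oscillate in time, and unique continuation carries this information to the center of the solution. This use of the complex dispersion surface goes back to Rellich-type theorems on embedded eigenvalues; see Kuchment and Vainberg \cite{KV}.

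The difficulty is that $\lam(t)$, and with it the velocity, may oscillate without bound at every scale. We deal with this by finding scales at which the curve traced by $z(t)$ is nearly a line. At such scales, time is a measure on the line, and we give separate arguments for the absolutely continuous and the singular case.

The paper is organized as follows. Section \ref{S:back} collects background material and Section \ref{S:carl} the Carleman estimates. Theorem \ref{T:rate} is proved in Section \ref{S:vir}. In Sections \ref{S:par} and \ref{S:mon} we study the parameters and the decay of an almost periodic solution, and in Section \ref{S:scale} we choose the scales. Sections \ref{S:lin} and \ref{S:non} contain the analysis of the tail. Theorem \ref{T:rig} is proved in Section \ref{S:rig} and Theorem \ref{T:main} in Section \ref{S:main}.

\section{Background on the cubic ZK equation}\label{S:back}

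We use the $H^1$ theory of \cite{Fa,LP}, reviewed in \cite[Section 8]{FHR}. If $\|u_0\|_{H^1}\le A$, there is a unique solution in $C([-\tau,\tau];H^1)\cap L^4_xL^\infty_{yt}$, with $\tau=\tau(A)$ and norm at most $CA$. It depends continuously on $u_0$ and inherits higher regularity. By scaling, for bounded mass, $\|\nabla u\|_2$ changes by at most a bounded factor during a time $c\|\nabla u(t)\|_2^{-3}$. A weak limit of such solutions is a solution in the same class, so the flow is weakly continuous in $H^1$. Energy identities below are justified by approximating the data.

If $f_t+\partial_x\Delta f=F$ and $\Psi(t,z)$ is a weight, then
\begin{equation}\label{kato}
\frac d{dt}\int\Psi f^2=\int(\Psi_t+\partial_x\Delta\Psi)f^2-\int\big[\Psi_x(3f_x^2+f_y^2)+2\Psi_yf_xf_y\big]+2\int\Psi fF .
\end{equation}
For $f=u$ the last term equals $\frac32\int\Psi_xu^4$. The inequality $\|g\|_2\lesssim\|\nabla g\|_1$, applied to $g=\omega u^2$, gives
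\begin{equation}\label{wGN}
\int\omega^2u^4\lesssim\|u\|^2_{L^2(\supp\omega)}\int\big(\omega^2|\nabla u|^2+|\nabla\omega|^2u^2\big).
\end{equation}
Let $\Psi=(e^{-2\delta x}+1/n)^{-1}$ with $0<\delta\le1$. Since $\int\Psi_xu^4\le\|u\|_4^2\|\Psi_x^{1/2}u\|_4^2$, we get from \eqref{GN} and \eqref{kato}
\begin{equation}\label{gron}
\frac d{dt}\int\Psi u^2\le C(1+\|u\|_4^4)\int\Psi u^2 .
\end{equation}

\begin{lemma}[Smoothing]\label{L:smooth}
Let $u$ be a solution on $[-1,0]$ with $\|u\|_{L^\infty H^1}+\|e^{\delta x}u(-1)\|_2\le A$, where $0<\delta\le1$. Then $\|e^{ax}u(0)\|_{H^k}\le C(k,A)\,a^{-C_k}$ for all $k$ and $0<a\le\delta/20$.
\end{lemma}

\begin{proof}
By \eqref{gron} and interpolation, $e^{ax}u$ is bounded in $H^{19/20}$. Hence $e^{ax}u^3=(e^{ax/3}u)^3$ is bounded in $H^{3/4}$. The free group conjugated by $e^{ax}$ is a multiplier of modulus $e^{t(a^3-a(3\xi_1^2+\xi_2^2))}$, so it gains $3/2$ derivatives at the cost $C(at)^{-3/4}$. By Duhamel's formula, a bound for $e^{ax}u^3$ in $H^\sigma$ gives one for $e^{ax}u$ in $H^{\sigma+1/2}$ at later times. We reach $H^{5/4}$, which is an algebra, and iterate.
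\end{proof}

By reflection, decay on the left gives smoothing backward in time. The next lemma is of a type introduced by Kenig, Ponce and Vega \cite{KPV}.

\begin{lemma}\label{L:kpv}
Let $a\in\R^2$, $f_t+\partial_x\Delta f=Vf+F$ on $[t_1,t_2]$, $e^{a\cdot z}f\in C([t_1,t_2];L^2)$ and $\|V\|_{L^1_tL^\infty_z}\le\frac14$. Then, with an absolute constant,
$$
\sup_t\|e^{a\cdot z}f(t)\|_2\lesssim\|e^{a\cdot z}f(t_1)\|_2+\|e^{a\cdot z}f(t_2)\|_2+\|e^{a\cdot z}F\|_{L^1_tL^2_z}.
$$
\end{lemma}

\begin{proof}
The Fourier transform of $e^{a\cdot z}f$ solves an ODE $h_t=P(\xi)h+G$. Integrate it from $t_1$ where $\re P\le0$ and from $t_2$ where $\re P>0$, and absorb the term containing $V$.
\end{proof}

\section{Carleman estimates}\label{S:carl}

For $v=(v_1,v_2)$ with $v_1\ge0$, let
$$\cL=\partial_t+\partial_x\Delta-v\cdot\nabla,\qquad D=(v_1-\partial_y^2)^{1/2}.$$
Given $\varphi(t,x)$, put $b=\varphi_x$ and $h=e^\varphi f$. Primes denote $x$-derivatives. We have $e^\varphi\cL f=\cS h+\mathcal Ah$, where
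\begin{align*}
\cS&=-3\partial_xb\,\partial_x+\mathcal U,& \mathcal U&=bD^2-b^3-b''-\varphi_t,\\
\mathcal A&=\partial_t+\partial_x^3+\mathcal B\partial_x+\tfrac12\mathcal B'-v_2\partial_y,& \mathcal B&=3b^2-D^2
\end{align*}
are symmetric and skew-symmetric. After a Fourier transform in $y$, integration by parts shows that $2(\cS h,\mathcal Ah)$ is the integral of
$$
9b'h_{xx}^2+(3\mathcal U'-3b_t-3b'''+6b\mathcal B'-3b'\mathcal B)h_x^2-\big(\mathcal U_t+\mathcal U'''+\mathcal B\mathcal U'+\tfrac32(b\mathcal B'')'\big)h^2 .
$$
Therefore
\begin{equation}\label{comm}
\iint e^{2\varphi}|\cL f|^2\ge\iint\big(|\cS h|^2+\mathcal C\big),
\end{equation}
where
\begin{align*}
\mathcal C&=b'\mathcal Q-2(b_t+b''')\big(3h_x^2+(Dh)^2\big)+(6b^2b_t+\varphi_{tt}+\varrho)h^2,\\
\mathcal Q&=9h_{xx}^2+6(Dh_x)^2+18b^2h_x^2+\big((D^2-3b^2)h\big)^2,\\
\varrho&=2b_t''+b^{(5)}+3b^2b'''+(b^3)'''-\tfrac92\big(b(b^2)''\big)'.
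\end{align*}

\begin{lemma}\label{L:carl}
There is $\ep_0>0$ with the following property. Let $f\in H^3(\R^3)$ have compact support in $(t,x)$. Suppose that on this support $b>0$, $0<b'\le\ep_0b^2$, $|\varphi_t|\le\ep_0b^3$, and
$$|\partial_t^i\partial_x^j\varphi|\le\ep_0\,b'\,b^{3i+j-2}\qquad\text{for } 2\le i+j\le6,\ (i,j)\ne(0,2).$$
Then
$$
\iint e^{2\varphi}\,b'\,(b^4f^2+b^2|\nabla f|^2)\lesssim\iint e^{2\varphi}|\cL f|^2 .
$$
\end{lemma}

\begin{proof}
Write $\cS h=-3bh_{xx}-3b'h_x+b(D^2-3b^2)h+(2b^3-b''-\varphi_t)h$. This gives $b'b^4h^2\lesssim|\cS h|^2+b'\mathcal Q$. Moreover,
$$b^2\int(Dh)^2dy=b^2\int\big(h(D^2-3b^2)h+3b^2h^2\big)dy\lesssim\int(\mathcal Q+b^4h^2)\,dy.$$
Thus $\iint(|\cS h|^2+b'\mathcal Q)$ controls $\iint b'\big(b^4h^2+b^2h_x^2+b^2(Dh)^2\big)$. The other terms of $\mathcal C$ are at most $C\ep_0$ times the last integrand.
\end{proof}

The lemma applies on $\{x\ge0,\ |t|\le L\}$ to the weight
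\begin{equation}\label{phi}
\varphi=ax-\sqrt{A+x}-\frac m2\log\big((A+x)^2+t^2\big)+\frac{x^2-\ep t^2}{L},\qquad a\ge a_0>0,\quad 0\le m\le1,
\end{equation}
if $A$ and $L\le\infty$ are large and $\ep\geq 0$ is small, depending only on $a_0$. Indeed, $b\ge a/2$ and $b'\approx(A+x)^{-3/2}+1/L$, while the other derivatives of order at least two are $O((A+x)^{-2}+\ep/L)$.

\begin{corollary}[Unique continuation]\label{C:uc}
Let $\cL f+\partial_x(Vf)=0$ for $|t|\le\tau$. Assume that on every set $\{x>-R\}$ we have $f\in H^3$ and $V,V_x\in L^\infty$. If $f=0$ for large $x$, then $f=0$.
\end{corollary}

\begin{proof}
By translation it suffices to show that $f(0)=0$ for $x>2$. Let $f=0$ for $x\ge R$ and take $\varphi=a(x^2-4R^2t^2/\tau^2)$. Cut $f$ off in $1\le x\le2$ and in $\tau/2\le|t|\le\tau$. For large $a$, Lemma \ref{L:carl} applies, the terms with $V$ are absorbed, and the errors from the cutoffs are $O(e^{4a})$ in norm. Let $a\to\infty$.
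\end{proof}

\section{Virial-type estimates and the self-similar rate}\label{S:vir}

We now prove Theorem \ref{T:rate}. The scheme, rescaling followed by unique continuation, is that of \cite{ESS}. Step 3 follows the idea of Froese and Herbst \cite{FH}.

\smallskip
\noindent\textbf{Step 1. A solution issued from a point.}
Suppose that the theorem fails. After a reflection, $u$ is defined for small $t>0$, and $\|\nabla u\|_2^2\approx\|u\|_4^4\approx t^{-2/3}$. By \eqref{kato},
\begin{equation}\label{flux}
\Big|\frac d{dt}\int\psi u^2\Big|\lesssim\|\nabla\psi\|_\infty t^{-2/3}+\|\nabla^3\psi\|_\infty .
\end{equation}
Hence the measures $u^2(t)\,dz$ are tight and converge as $t\to0$. By \eqref{wGN} and a partition of unity, some disc of radius $t^{1/3}$ carries mass at least $c>0$. So the limit has an atom, say of mass $m$ at the origin.

Let $U$ be a weak limit of $\mu u(\mu^3t,\mu z)$ as $\mu\to0$. It is a solution on $(0,\infty)$ with $\|\nabla U(t)\|_2\lesssim t^{-1/3}$. If $\psi$ is a bump function with $\psi(0)=1$, then \eqref{flux} gives
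$$\Big|\int\psi(z/R)\,U^2(t)-m\Big|\lesssim t^{1/3}/R+t/R^3.$$
Thus $M[U]=m$ and $U^2(t)\to m\delta_0$ as $t\to0$. Put $w(s,z)=t^{1/3}U(t,t^{1/3}z)$ with $s=\log t$, so that
$$w_s+\partial_x(\Delta w+w^3)=\tfrac13(w+z\cdot\nabla w).$$
Integrating \eqref{flux} and \eqref{gron} from $t=0$, and using scaling, we obtain
\begin{equation}\label{wb}
\|w(s)\|_{H^1}^2+\int(|x|+e^{x})\,w^2(s)\le C,\qquad s\in\R .
\end{equation}

\noindent\textbf{Step 2. A weighted Strichartz estimate.}
The derivatives of $U$ solve $f_t+\partial_x(\Delta f+3U^2f)=0$. Consider this equation on $[1-\tau,1]$. The free kernel is $O(|t|^{-2/3})$ by \cite[Proposition 9.1]{FHR}, so the free group maps $L^2$ into $L^5_{tz}$, and hence into $L^4_{tz}$ locally in time. The dual of the local smoothing estimate and the Christ-Kiselev lemma, used as in \cite[Section 8]{FHR}, give
$$
\|f\|_{L^\infty L^2\cap L^4_{tz}}\lesssim\|f(1)\|_2+\|U^2f\|_{L^1_xL^2_{yt}}\lesssim\|f(1)\|_2+\tau^{1/2}\|f\|_{L^\infty L^2}.
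$$
Fix a small $\tau$, with $(1-\tau)^{1/3}\ge\frac78$. Then $\|f\|_{L^4_{tz}}\lesssim\|f(1)\|_2$.

Next, for $g=e^{-x}f$, identity \eqref{kato} gives
$$-\frac d{dt}\|g\|_2^2+\|\nabla g\|_2^2\lesssim\|g\|_2^2+\|U^2\|_4\|g\|_4\|g\|_{H^1}.$$
By Gronwall's lemma and \eqref{GN}, $\|e^{-x}f\|_{L^4_{tz}}\lesssim\|e^{-x}f(1)\|_2$. Splitting $f(1)$ at $x=r$ and using both bounds, we get
\begin{equation}\label{split}
\|f\|^2_{L^4_{tz}(x<r)}\lesssim\int\min(1,e^{2(r-x)})f(1)^2 .
\end{equation}

For small $\ep>0$ and $n\ge1$ define
$$\theta(x)=(e^{\ep x}+1/n)^{-1},\qquad Y(s)=\int\theta\,(|\nabla w|^2+\la x\ra w^2),\qquad X=\sup_s\int_s^{s+1}Y .$$
In Steps 2 and 3 constants do not depend on $\ep$ and $n$. Integrating \eqref{split} against $|\theta'(r)|\,dr$ gives $\|\theta f^2\|_{L^2_{tz}}\lesssim\int\theta f(1)^2$. For $x\le0$ and $1-\tau\le t\le1$ we have $\theta(x/t^{1/3})^{7/8}\lesssim\theta(x)$. By scaling, on each interval $[s_1-\tau,s_1]$,
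\begin{equation}\label{str}
\|\nabla w\|_{L^4_{sz}}\lesssim1,\qquad\|\theta^{7/16}\nabla w\|^2_{L^4_{sz}(x<0)}\lesssim Y(s_1).
\end{equation}

\noindent\textbf{Step 3. Decay on the left.}
Our virial-type quantity is
$$\mathcal V=\int\theta\,\big(3w_x^2+w_y^2+\tfrac x3w^2\big).$$
Apply \eqref{kato} to $w_x$, $w_y$ and $w$. For a weight $\Psi(x)$, the dilation term contributes $-\frac13\int x\Psi'f^2$, and an additional $\frac23\int\Psi f^2$ when $f$ is a derivative of $w$. Since $|\theta^{(j)}|\lesssim\ep^j\theta$, completing the square gives
$$
\mathcal V'=\int\theta\big(w_x^2+\tfrac13w_y^2-\tfrac x9w^2\big)-\int\theta'\big(3w_{xx}+w_{yy}-\tfrac x3w\big)^2+\frac12\int(x\theta)'w^4+O(\ep^2Y+\mathcal N),
$$
where $\mathcal N=\int\theta|w|(|w|+|\nabla w|)|\nabla w|^2$. We have $\theta'<0$ and $(x\theta)'\ge-C$. With \eqref{wb}, this yields
$$\mathcal V'\ge cY-C-C\mathcal N,\qquad|\mathcal V|\le3Y.$$
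Multiply by $e^{-\gamma|s-s_0|}$, with $\gamma>0$ small, and integrate. We find $X\lesssim1+\sup_s\int_s^{s+1}\mathcal N$.

By \eqref{str}, the region $x>-1/\ep$ contributes $O(1)$ to the last integral. In the remaining region we use
$$\int_{x<-1/\ep}\theta^{1/2}w^4\le(\ep Y)^{1/2}\|w\|_6^3,$$
H\"older's inequality, and \eqref{str} at times $s_1$ for which $Y(s_1)\lesssim X$. The result is
$$X\le C_0+C_0(\ep X)^{1/8}X .$$
We may assume, by \eqref{wb}, that $X\le C_0$ when $n=1$. Doubling $n$ at most doubles $X$. If $\ep$ is small, induction gives $X\le2C_0$ for all $n=2^j$. Thus $\int_s^{s+1}\int e^{-\ep x}w^2\le C$. Lemma \ref{L:smooth}, used in both time directions, now shows that $e^{2\delta|x|}w(s)$ is bounded in every $H^k$, for some $\delta>0$.

\smallskip
\noindent\textbf{Step 4. Conclusion.}
Let $a$ be large, and then let $\eta>0$ be small. Choose $\Phi$ such that $\Phi'$ is monotone, equals $-\delta$ near $-\infty$, and equals $-a$ for $x\ge-1/\eta$. We also require $|\Phi^{(j)}|\le\eta/|x|$ for $2\le j\le6$, which is possible because $\int^\infty dx/x=\infty$. We use \eqref{comm} with $v=0$ and
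$$\varphi=\Phi(x/t^{1/3})+\tfrac12\log t .$$
By scaling it suffices to compute at $t=1$, where
$$\varphi_t=-\tfrac13xb+\tfrac12,\qquad b_t=-\tfrac13(b+xb'),\qquad\varphi_{tt}=\tfrac49xb+\tfrac19x^2b'-\tfrac12 .$$
Substituting, we get
\begin{equation}\label{ss}
\int\mathcal C-\tfrac43(\cS h,h)=\int\Big(\tfrac23|b|\,(3h_x^2+h_y^2+b^2h^2)+\tfrac16h^2\Big)+O_a(\eta\mathcal R),
\end{equation}
where
$$\mathcal R=\int_{x<-1/\eta}\big(|x|^{-1}|\nabla^2h|^2+|\nabla h|^2+|x|h^2\big).$$

Since $\cS h=-b(3h_{xx}+h_{yy}-\frac x3h)+O_a(|h|+|h_x|)$ and $|b|\ge\delta$, we have
$$\|3h_{xx}+h_{yy}-\tfrac x3h\|_2\lesssim_a\|\cS h\|_2+\|h\|_{H^1}.$$
Pairing with a cutoff of $h$ to $x<0$ bounds $\int_{x<-1}|x|h^2$. Elliptic regularity then bounds the second derivatives, and $\mathcal R\lesssim_a\|\cS h\|_2^2+\|h\|_{H^1}^2$. Also, $\int|b|^3h^2\ge a^3(\|h\|_2^2-\eta\mathcal R)$. Hence, for small $\eta$, \eqref{ss} implies
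$$\int(|\cS h|^2+\mathcal C)\ge\tfrac13a^3t^{-2}\|h\|_2^2\qquad\text{for all }t>0.$$

Take $f=\chi(\log t)U$ with $\chi\in C_c^\infty$. Since $|UU_x|\le C/t$, inequality \eqref{comm} gives
$$
a^3\int\chi^2\|e^\Phi w\|_2^2\,ds\le C\int(\chi^2+\chi'^2)\|e^\Phi w\|_2^2\,ds,
$$
with $C$ independent of $a$. The norm $\|e^\Phi w(s)\|_2$ is bounded above and below in $s$. We obtain a contradiction by taking $a^3>2C$ and $\chi$ slowly varying. \qed

\section{Almost periodic solutions and parameter estimates}\label{S:par}

In Sections \ref{S:par}--\ref{S:rig}, $u$ is almost periodic and $E[u]\le0$. A \emph{copy} of $u$ is its image under translations and scaling. Unless stated otherwise, constants depend only on the set \eqref{orbit}, and so are the same for all copies.

By compactness and $E\le0$, we have $\|\nabla u\|_2\approx\|u\|_4^2\approx\lam^{-1}$. By the local theory and \eqref{kato}, during a time $c\lam^3$ the scale changes by a bounded factor and the center by $O(\lam)$. We may therefore take $\lam$ and $z$ of class $C^1$, with
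\begin{equation}\label{mod}
|\lam'|+|z'|\lesssim\lam^{-2}.
\end{equation}
At a finite endpoint $T_\pm$ we have $\lam\to0$.

By weak continuity and conservation of mass, each element of the closure of \eqref{orbit} generates an almost periodic solution with $E\le0$. Up to scaling and translation, this solution stays in that closure. We call it a \emph{limit} of $u$. It suffices to prove Theorem \ref{T:rig} for a limit of $u$. The next selection argument is adapted from \cite{KTV}.

\begin{lemma}\label{L:bdd}
Some limit of $u$ has $\sup_t\lam(t)<\infty$.
\end{lemma}

\begin{proof}
The variable $\sigma=\int\lam^{-3}dt$ ranges over $\R$, and $\log\lam$ is Lipschitz in $\sigma$. Suppose that for each $A$ there is $\sigma_0$ with $\lam\le2\lam(\sigma_0)$ on $[\sigma_0-A,\sigma_0+A]$. Then a limit taken at these points has bounded scale.

Otherwise, fix $A$ for which there is no such point. Starting from any $\sigma_0$, let $\sigma_{k+1}$ maximize $\lam$ on $[\sigma_k-A,\sigma_k+A]$. Then $\lam(\sigma_{k+1})>2\lam(\sigma_k)$. The sequence $\sigma_k$ is monotone, by maximality, and we may assume that it increases. Summing a geometric series, we see that $\lam(t)\approx t^{1/3}$ as $t\to+\infty$. A limit taken as $t\to+\infty$ is, after a time translation, a solution on $(0,\infty)$ with $\|\nabla u(t)\|_2\approx t^{-1/3}$. Its reflection contradicts Theorem \ref{T:rate}.
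\end{proof}

From now on we assume that $\lam\le1$ for $u$ itself. We parametrize the path by
$$s=\int\lam^{-2}dt .$$
By \eqref{mod}, $z$ and $\lam$ are Lipschitz functions of $s$.

\begin{lemma}[Drift]\label{L:drift}
There are $c_1,C_1>0$ such that, for $s_1<s_2$,
$$x(s_2)-x(s_1)\ge c_1(s_2-s_1)-C_1\sup_{[s_1,s_2]}\lam .$$
\end{lemma}

\begin{proof}
Let $\Lambda$ be the supremum and let $R$ be large. Choose $\Psi(x)$ with $0\le\Psi'\le1$, $|\Psi'''|\lesssim(R\Lambda)^{-2}$ and $|\Psi|\lesssim s_2-s_1+R\Lambda$, such that $\Psi'=1$ within distance $R\Lambda$ of $x([s_1,s_2])$. By \eqref{kato} and compactness in $L^4$,
$$
\frac d{dt}\int\Psi u^2\ge\int\big(\tfrac32u^4-3u_x^2-u_y^2\big)-o_R(1)\lam^{-2}=2\|u_y\|_2^2-6E[u]-o_R(1)\lam^{-2}.
$$
The inequality $\|u\|_4^4\lesssim\|u\|_2^2\|u_x\|_2\|u_y\|_2$ gives $\|u_y\|_2\gtrsim\lam^{-1}$. Finally,
$$\int\Psi u^2=M[u]\Psi(x(t))+O(R\Lambda)+o_R(1)\|\Psi\|_\infty.$$
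Integrate in time and fix $R$.
\end{proof}

By \eqref{mod}, the lemma also holds for $\ell=x+\kappa y$ in place of $x$, if $|\kappa|\le\kappa_0$ and $\kappa_0$ is small. Define the scale-invariant quantity
$$
S(s_0,R)=\int_{T_-}^{T_+}\frac{dt}{(R+|s(t)-s_0|)^3}.
$$
The path spends a time $\gtrsim\lam(s)^3$ in the interval $|s'-s|\le c\lam(s)$. Hence, if $S(s_0,R)$ is small,
\begin{equation}\label{lamS}
\lam(s)\lesssim S(s_0,R)^{1/3}\,(R+|s-s_0|)\qquad\text{for all }s .
\end{equation}

\section{Monotonicity and decay away from the center}\label{S:mon}

The next result is a form of the Martel-Merle monotonicity \cite{MM00}, with oblique weights as in \cite{CMPS}. It requires no lower bound on $\lam$. Fix $K\ge2C_1$ so large that the mass outside the disc $|z-z(t)|\le K\lam(t)/2$ is below a small absolute constant. For $\ell=x+\kappa y$ with $|\kappa|\le\kappa_0$, put
$$\gamma(t)=\sup_{t'\le t}\big(\ell(z(t'))+K\lam(t')\big).$$

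\begin{proposition}\label{P:ext}
The following hold for $u$ and its copies, for all $k\ge0$.
\begin{enumerate}
\item[(i)] Let $\ell_*>\gamma(t_0)$, $\rho=\ell_*-\gamma$ and $\Sigma(t)=\int_{T_-}^t\rho^{-3}dt'$. If $\Sigma(t_0)\le1$, then
$$\|\nabla^ku(t_0)\|_{L^2(\ell>\ell_*)}\lesssim_k\rho(t_0)^{-k}\exp\big(-c\,\Sigma(t_0)^{-1/2}\big).$$
\item[(ii)] If $S(s_0,R)$ is small enough, then
$$\|\nabla^ku(s_0)\|_{L^2(|z-z(s_0)|>R)}\lesssim_kR^{-k}\exp\big(-c\,S(s_0,R)^{-1/2}\big).$$
\end{enumerate}
\end{proposition}

\begin{proof}
For each $k$, (ii) follows from (i). Indeed, take $\ell_*=\ell(z(s_0))+\kappa_0R/2$. Lemma \ref{L:drift} and \eqref{lamS} give $\rho\gtrsim R+|s-s_0|$. The two half-planes with $\kappa=\pm\kappa_0$ and their reflections cover the exterior of the disc.

To prove (i), let $\xi=(\ell-\ell_*)/\rho(t)$. The mass in $\{\xi>-1\}$ is small, $\rho$ is nonincreasing, and $\xi_t\le0$ where $\xi\le0$. For a nondecreasing weight $\Psi(t,\ell)$, the bracket in \eqref{kato} is at least $\frac12\Psi'|\nabla f|^2$.

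\smallskip
\noindent\textbf{Step 1. The mass.}
For $\mu\ge10$, let $\Psi=\phi(\xi)$, where $\phi$ increases from $0$ to $1$ on $[-\frac34,-\frac12]$ and
$$|\phi'''|+\phi''^2/\phi'\lesssim\mu^3(\phi+e^{-\mu/4}).$$
One can take $\phi'$ proportional to $e^{\mu\xi}\chi^2$, with $\chi$ a cutoff at scale $1/\mu$. By \eqref{kato} and \eqref{wGN},
$$\frac d{dt}\int\Psi u^2\lesssim\frac{\mu^3}{\rho^3}\Big(\int\Psi u^2+e^{-\mu/4}\Big).$$
As $t\to T_-$, either $s\to-\infty$ and $\rho\to\infty$, or $\lam\to0$. In both cases $\int\Psi u^2\to0$. Gronwall's lemma with $\mu=c\,\Sigma(t)^{-1/2}$ gives
\begin{equation}\label{mass}
\|u(t)\|_{L^2(\xi>-1/2)}\lesssim\exp\big(-c\,\Sigma(t)^{-1/2}\big),\qquad t\le t_0.
\end{equation}
This proves the case $k=0$.

\smallskip
\noindent\textbf{Step 2. No contribution from $T_-$.}
By scaling, we may work with $u$ itself. Then $dt\le ds$, so $S(s,R)\lesssim R^{-2}$, and $u$ decays exponentially in $L^2$ away from $z(t)$, uniformly in $t$. Lemma \ref{L:smooth}, applied at scale $\lam(t)$ in both time directions, and interpolation give
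$$\|e^{\delta|z-z(t)|}\nabla^ku(t)\|_2\lesssim_k\lam(t)^{-C_k}$$
for some $\delta>0$. Let $\tau=\min(1,t-T_-)$. Near $T_-$ we have $\int\la s\ra^{-2}ds<\infty=\int\tau^{-2}dt$. Hence $\lam^{-1}\le\la s\ra/\tau$ along a sequence $t_j\to T_-$. Since $\rho\gtrsim\la s\ra$, we also have $\Sigma(t)\lesssim\min(\tau,\la s\ra^{-2})$, with constants depending here on $u$ and $\ell_*$. Interpolating with \eqref{mass}, we see that all polynomially weighted Sobolev norms of $u(t_j)$ on $\{\xi>-\frac12\}$ tend to zero. The estimates below may thus be integrated from $T_-$.

\smallskip
\noindent\textbf{Step 3. The energy.}
Let $\Psi=\phi(\xi)$, where $\phi(-\infty)=0$ and $\phi'=\chi^4$ for a bump function $\chi\in C_c^\infty(-\frac12,-\frac38)$. With $e=|\nabla u|^2-\frac12u^4$ and $W=\Delta u+u^3$,
$$
\frac d{dt}\int\Psi e=\int\Psi_te-\int\Psi'W^2+2\int(\nabla\Psi\cdot\nabla u)W_x .
$$
Since $\Psi_t\le0$, \eqref{wGN} bounds the first term by $C|\rho'|\rho^{-3}$. The quadratic part of the other two terms is given by \eqref{kato} for $f=u_x,u_y$. In units where $\rho=1$, these two terms are therefore at most
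$$-\frac14\mathcal D^2+C\int\chi^2|\nabla u|^2+C\int\chi^4(u^6+u^2|\nabla u|^2),\qquad\mathcal D=\|\chi^2\nabla^2u\|_2 .$$
Let $m=\|u\|_{L^2(\supp\chi)}$, which is small. The Gagliardo-Nirenberg inequalities give
$$\|\chi\nabla u\|_2^2+\|\chi u\|_\infty^2\lesssim m(\mathcal D+m).$$
Hence $\frac d{dt}\int\Psi e\lesssim\rho^{-5}+|\rho'|\rho^{-3}$. Integrating, and using \eqref{wGN} once more, we get $\|\nabla u(t)\|_{L^2(\xi>-3/8)}\lesssim1/\rho(t)$. The same holds with a larger $\ell_*$. Thus, with $d=\rho+|\ell-\ell_*|$,
\begin{equation}\label{H1}
\|\nabla u(t)\|_{L^2(\xi>-3/8,\ d\approx R)}\lesssim1/R .
\end{equation}

\noindent\textbf{Step 4. Higher derivatives.}
Let $\chi$ increase from $0$ to $1$ on $[-\frac14,-\frac18]$. For $p$ large, let $\Psi=\int_{-\infty}^\ell\chi(\xi)^p\,d\ell$. Then $\Psi_t\le0$ and $\Psi\le d\chi^p$. By \eqref{kato},
$$
\frac d{dt}\int\Psi|\nabla^ku|^2+\frac12\int\chi^p|\nabla^{k+1}u|^2\lesssim\int d^{-2}\chi^{p-2}|\nabla^ku|^2+\int d\,\chi^p|\nabla^ku|\,|\nabla^{k+1}(u^3)| .
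$$
Rescale the region $d\approx R$ to $R=1$. There $u$ is bounded in $H^1$, by \eqref{H1}. Cover the part where $\chi>0$, with bounded overlap, by discs $B$ of radius $c\chi$. On each disc, interpolation between $H^1$ and $H^{k+1}$ bounds the right side by
$$C\chi^{p-C_k}\|u\|_{H^1(B)}^{1/2k}\|u\|_{H^{k+1}(B)}^{2-1/2k}\le\ep\int_B\chi^p|\nabla^{k+1}u|^2+C_\ep\|u\|_{H^1(B)}^2 .$$
Summing over $B$ and over dyadic $R\ge\rho$, we obtain $\frac d{dt}\int\Psi|\nabla^ku|^2\lesssim\rho^{-2k-2}$. Hence $\|\nabla^ku(t_0)\|_{L^2(\xi>-1/16)}\lesssim\rho(t_0)^{-k}$ for all $k$. Interpolation with \eqref{mass} gives (i).
\end{proof}

\section{Choice of scales}\label{S:scale}

\begin{lemma}\label{L:inf}
The range of $s$ is unbounded.
\end{lemma}

\begin{proof}
Otherwise $T_\pm$ are finite, $z(t)$ is bounded and $S(s,R)\lesssim R^{-3}$. By Proposition \ref{P:ext}, $u$ and its derivatives are $O(e^{-c|z|^{3/2}})$ for large $|z|$. Let $f=\chi(x-R)u$, where $\chi$ increases from $0$ to $1$ on $[0,1]$ and $R$ is large. Since $\lam\to0$ at $T_\pm$, we have $\|e^{ax}f(t)\|_2\to0$ there for every $a>0$. Lemma \ref{L:kpv}, with $V=-3uu_x1_{x>R}$, gives $\|e^{ax}f(t)\|_2\le Ce^{a(R+1)}$ with $C$ independent of $a$. So $u=0$ for $x>R+1$, and $u=0$ by Corollary \ref{C:uc}. This is a contradiction.
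\end{proof}

After a reflection, the range of $s$ contains $[0,\infty)$. Let $T(J)$ be the time during which $s(t)\in J$. Under scaling, $s$ behaves as a length and $T$ as a length cubed.

\begin{proposition}\label{P:scale}
There are copies $u_n$ of $u$, normalized by $s=t=0$ and $z=0$ at a base point, and numbers $L=L_n\to\infty$, such that:
\begin{enumerate}
\item[(a)] $S(0,L)\lesssim L^{-2}$ and $T_-/L\to-\infty$;
\item[(b)] $z(\sigma L)/L\to\theta\sigma$ locally uniformly in $\sigma\in\R$, where $\theta\in\R^2$ and $\theta_1>0$;
\item[(c)] the measures $\nu_n(J)=T(LJ)/L$ converge vaguely to a measure $\nu$ with $\nu([-1,1])\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal D_k$ be the family of maximal dyadic intervals with $T(J)\ge8^{-k}|J|^3$. Since $T(J)\le|J|$, these intervals have length at most $8^{k/2}$, and they cover the range of $s$. By maximality, $T(J)<8^{1-k}|J|^3$. In particular, the families $\mathcal D_k$ are pairwise disjoint.

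Fix $n$, and let $J_0$ be a dyadic interval of length $8^n$ far to the right. For $n\le k<2n$, let
$$
G_k(s)=\sum_{J\in\mathcal D_k,\ s\notin J}\min\Big(1,\frac{\ep^3|J|^3}{\operatorname{dist}(s,J)^3}\Big).
$$
The term of index $J$ has integral $3\ep|J|$ over $\R$. Its integral over $J_0$ is at most $\ep^3|J|j^{-3}$ if $\operatorname{dist}(J,J_0)\ge j|J_0|$, $j\geq1$. Hence $\int_{J_0}G_k\lesssim\ep|J_0|$. Fix $\ep$ so that $G_k<1$ on half of $J_0$. Call $J\in\mathcal D_k$, $J\subset J_0$, \emph{good} if it contains a point $s_J$ with $G_k(s_J)<1$. Then
\begin{equation}\label{good}
S(s_J,|J|)\lesssim8^{-k}\approx T(J)/|J|^3 .
\end{equation}
The good intervals, for $n\le k<2n$, have total length at least $n|J_0|/2$.

Let $\beta(J)$ be the distance in $L^\infty(J)$ from $z(s)$ to the affine maps, divided by $|J|$. The theorem of Dorronsoro and Jones \cite{Do,Jo} states that, for a Lipschitz function and each $A\ge1$,
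$$\sum_{J\subset J_0\text{ dyadic}}\beta(AJ)^2|J|\le C_A|J_0|,$$
where $AJ$ is the concentric dilate and $C_A$ depends also on the Lipschitz constant. So some good interval has $\beta(AJ)^2\le2C_A/n$. Let $A$ tend to infinity slowly with $n$.

Take $s_J$ as base point, and rescale so that $|J|=T(J)=L$. Then $L\approx8^{k/2}\to\infty$, and \eqref{good} gives the first part of (a). The second part holds if $J_0$ is far enough to the right: either the time elapsed before $J_0$ tends to infinity, or $T(J_0)$ tends to zero. Along a subsequence we get (b) and (c). Finally, $\theta_1\ge c_1$ by Lemma \ref{L:drift} and \eqref{lamS}.
\end{proof}

\section{Linear decay estimates along a straight path}\label{S:lin}

In this section and the next we consider sequences of functions with a parameter $L=L_n\to\infty$, and we omit the index $n$. A quantity is \emph{moderate} if it is at most $e^{o(L)}$. It is \emph{negligible} if it is $O(e^{-cL})$ for some $c>0$. The constant $c$ may decrease from line to line. On a region $|z|\le c'L$, with $c'$ small enough, a negligible error is smaller than any given exponential $e^{-a\cdot z}$. We also use repeatedly that, if all derivatives of a function are bounded, an exponential bound for the function passes to its derivatives with an arbitrarily small loss in the rate.

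Fix an even $\vartheta\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, with inverse Fourier transform $\check\vartheta$. For $\eta>0$ define the time frequency projections
$$
h^{\le\eta}=\big(\eta\check\vartheta(\eta t)\,e^{-t^2/L}\big)*_th,\qquad h^{>\eta}=h-h^{\le\eta}.
$$
The multiplier is $\vartheta(\omega/\eta)$ convolved with a Gaussian of variance $\approx1/L$. Let $h$ be supported in $|t|\le L$, with bounded derivatives. Up to negligible errors, $h^{\le\eta}$ has frequencies in $|\omega|\le4\eta$ and $h^{>\eta}$ has frequencies in $|\omega|\ge\eta$. Hence $((h^{\le\eta})^3)^{>12\eta}$ is negligible. If $\cL h=-\partial_x(h^3)+\cE$ for $|t|\le L/2$, then, up to a negligible error,
\begin{equation}\label{filt}
\cL h^{>12\eta}=-\partial_x\big[h^3-(h^{\le\eta})^3\big]^{>12\eta}+\cE^{>12\eta}\qquad\text{for }|t|\le L/4 .
\end{equation}
The expression in brackets is $h^{>\eta}$ times a quadratic form in $h$ and $h^{\le\eta}$.

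\begin{proposition}\label{P:lin}
Let $v=(1,\kappa)$ with $\kappa\le0$. Let $h$ be supported in $|t|\le L$, with all derivatives bounded, and suppose that $|h|\le e^{o(L)-\delta|z|}$ for $|z|\le L$, where $\delta>0$. Assume that $\cL h=-\partial_x(h^3)+\cE$ for $|t|\le L/2$, with $\cE$ supported in $|z|\le o(L)$. Then for all $\eta,B>0$ there is $c>0$ such that
$$|h^{>\eta}(t,z)|\le e^{o(L)-B|x+\sqrt3y|}\qquad\text{for }|t|+|z|\le cL .$$
\end{proposition}

\begin{proof}
As in \cite{GH}, we use the coordinates $X=x-\sqrt3y$ and $Y=x+\sqrt3y$. Then
$$\cL=\partial_t+p(\partial_X)+q(\partial_Y),\qquad p(\alpha)=4\alpha^3-v_X\alpha,\qquad q(\beta)=4\beta^3-v_Y\beta,$$
where $v_X=1-\sqrt3\kappa>0$ and $v_Y=1+\sqrt3\kappa\le v_X$. Put
$$P=p(\alpha)+q(\beta),\qquad\alpha_0=\tfrac12\sqrt{v_X},\qquad\beta_0=\tfrac12\sqrt{\max(v_Y,0)} .$$

Let $\Omega(g)$ be the interior of the set of $(A,B)\in\R^2$ such that $|g|\le e^{o(L)-AX-BY}$ on $|t|+|z|\le cL$, for some $c>0$. This set is convex, and $\Omega(g_1g_2)\supset\Omega(g_1)+\Omega(g_2)$. It does not shrink under differentiation or under the frequency projections. We have $0\in\Omega(h)$ and $\Omega(\cE)=\R^2$.

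\smallskip
\noindent\textbf{Step 1. Representation formulas.}
Let $f$ be $h$ or $h^{>\eta}$. Fix a compact convex set $\mathcal O\subset\Omega(\cL f)$ which contains a neighborhood of $0$, and let $c'$ be small. Let $\chi_1(t)$ be the indicator function of $[-2c'L,2c'L]$ convolved with a Gaussian of variance $L$, and smoothly truncated in $3c'L\le|t|\le4c'L$. Let $\chi_2(z)$ be a smooth cutoff to $|z|\le c'L$. Then
$$\cL(\chi_1\chi_2f)=G+\cE_1+\cE_2,\qquad G=\chi_1\chi_2\cL f,\qquad\cE_1=\chi_1'\chi_2f,$$
and $\cE_2$ is negligible. Write
$$G(t,\alpha,\beta)=\int e^{\alpha X+\beta Y}G\,dXdY,\qquad\widehat G(\zeta,\alpha,\beta)=\int e^{-\zeta t}G(t,\alpha,\beta)\,dt .$$
These functions are entire. For $\re(\alpha,\beta)\in\mathcal O$ and $\zeta\in i\R$ they are moderate, with rapid decay in the imaginary directions. If $f=h^{>\eta}$, then $\widehat G(i\omega,\alpha,\beta)$ is negligible for $|\omega|\le\eta/2$ and $\re(\alpha,\beta)\in\mathcal O$. For imaginary $\alpha,\beta$ this follows from the Gaussian decay of $\widehat\chi_1$. The general case follows by the three lines theorem, since $\Omega(\cL f)$ is open.

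The error $\cE_1(t')$ is negligible unless $|t'|\ge c'L$. Moreover, if $|t'|\ge c'L$, $\beta\in i\R$ and $|t|+|X|\le cL$, then
\begin{equation}\label{E1}
\int_{i\R}e^{(t-t')P-\alpha X}\cE_1(t',\alpha,\beta)\,d\alpha\quad\text{is negligible.}
\end{equation}
To see this, move $\alpha$ to the line $\re\alpha=\pm\delta'$, with $\delta'$ small. On this line $\pm\re p\le-\frac12v_X\delta'$, and we choose the sign of $t-t'$. Now define
$$F_-=\int_{-\infty}^te^{(t-t')P}G(t')\,dt',\qquad F_+=-\int_t^\infty e^{(t-t')P}G(t')\,dt' .$$
Duhamel's formula shows that, for $|t|+|z|\le cL$ and up to a negligible error,
\begin{equation}\label{rep}
f=\frac1{(2\pi i)^2}\iint_{(i\R)^2}e^{-\alpha X-\beta Y}F_\mp\,d\alpha\,d\beta .
\end{equation}
For $\re(\alpha,\beta)\in\mathcal O$, the function $F_-$ is moderate where $\re P\le0$, and $F_+$ is moderate where $\re P\ge0$.

Finally, $\chi_1\chi_2f$ has compact support, so the transform of $G+\cE_1+\cE_2$ vanishes at $\zeta=P$. By \eqref{E1}, the entire function
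$$H_0(\beta)=\int_{i\R}e^{tP-\alpha X}\,\widehat G(P,\alpha,\beta)\,d\alpha$$
is negligible for $\beta\in[-i,i]$ and $|t|+|X|\le cL$. This expresses the absence of radiation.

\smallskip
\noindent\textbf{Step 2. Decay of $h$.}
We have $\re q\le0$ for $0\le\re\beta\le\beta_0$, and $\re p\ge0$ for $-\alpha_0\le\re\alpha\le0$. Shifting contours in \eqref{rep}, we see that a point $(0,B)$ with $0\le B<\beta_0$, or $(-A,0)$ with $0\le A<\alpha_0$, lies in $\Omega(h)$ whenever it lies in $\Omega(\cL h)$. Since $\Omega(\cL h)\supset3\Omega(h)$, iteration shows that all these points lie in $\Omega(h)$. By convexity,
\begin{equation}\label{rect}
[-\alpha_0,0]\times[0,\beta_0]\subset3\Omega(h)\subset\Omega(\cL h^{>\eta}).
\end{equation}

\noindent\textbf{Step 3. Crossing the dispersion surface.}
Let $f=h^{>\eta}$, $B>\beta_0$ and $(0,B)\in\Omega(\cL f)$. We claim that $|f|\le e^{o(L)-BY}$ on $|t|+|z|\le cL$. We may assume $Y\ge0$. Let $\mathcal O$ contain $(0,B)$ and the rectangle \eqref{rect} in its interior.

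In \eqref{rep}, with $F_-$, shift $\beta$ to the line $\re\beta=B$. On the bounded segment of this line where $\re q>0$, write $F_-=F_++e^{tP}\widehat G(P,\alpha,\beta)$. We obtain
$$
f=O(e^{o(L)-BY})+\frac1{(2\pi i)^2}\int_{\Gamma_0}e^{-\beta Y}H_0(\beta)\,d\beta,
$$
where $\Gamma_0$ is any path joining the ends of the segment. We take $\Gamma_0$ in $\{\re q=0,\ 0\le\re\beta\le B\}$, passing through $\beta_0$. It is an arc of hyperbola if $v_Y>0$. Otherwise it consists of two arcs and a piece of the imaginary axis. It remains to show that $H_0$ is negligible on $\Gamma_0$.

Let $\sigma_0=(v_X/3)^{3/2}$. The function
$$\alpha(\sigma)=-\sqrt{v_X/3}\,\sin\big(\tfrac13\arcsin(\sigma/\sigma_0)\big)$$
is the inverse of $p$ which preserves $i\R$. It is holomorphic outside the real half-lines $\pm[\sigma_0,\infty)$. If $|\re\alpha|=\alpha_0/\sqrt3$, then $|\re p|\ge\sigma_0$, with equality only for real $\alpha$. Hence $-\alpha_0/\sqrt3\le\re\alpha(\sigma)\le0$ for $0\le\re\sigma\le\sigma_0$. Define
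$$
H(\beta)=i\int_{|\omega|\ge\eta/2}e^{i\omega t-\alpha(\sigma)X}\,\widehat G(i\omega,\alpha(\sigma),\beta)\,\alpha'(\sigma)\,d\omega,\qquad\sigma=i\omega-q(\beta).
$$
Where $\re q=0$ and $0\le\re\beta\le B$, a change of variable shows that $H$ equals $-H_0$ up to a negligible error. (The sign comes from $\alpha'<0$ on $i\R$.)

For $\beta\in[0,\beta_0]$ we have $0\le-q(\beta)\le\sigma_0$, because $v_Y\le v_X$. Also $|\im\sigma|\ge\eta/2$, so $\sigma$ stays away from the branch points. By \eqref{rect}, $H$ is therefore holomorphic and bounded by $e^{o(L)+C|X|}$ on a fixed connected neighborhood of
$$[-i,i]\cup[0,\beta_0]\cup\Gamma_0 .$$
On $[-i,i]$ it is $O(e^{-c_2L})$ for some $c_2>0$, by Step 1. The two-constants theorem gives $|H|\le e^{-c_3L+C|X|+o(L)}$ on $\Gamma_0$, with $c_3>0$. This is negligible for $|X|\le cL$, and the claim follows.

\smallskip
\noindent\textbf{Step 4. Iteration.}
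Suppose that $(0,B)\in\Omega(h^{>\eta})$ for all $\eta$. By \eqref{filt}, $(0,B+\delta_1)\in\Omega(\cL h^{>\eta})$ for all $\eta$, with a fixed $\delta_1>0$. By Steps 2 and 3, $(0,B+\delta_1/2)\in\Omega(h^{>\eta})$ for all $\eta$. So this holds for all $B\ge0$. The reflection $(t,z)\mapsto(-t,-z)$ gives the same for $B\le0$.
\end{proof}

\section{Nonlinear estimate at a contact point}\label{S:non}

Proposition \ref{P:lin} gives information only at distances larger than the deviation of the path from a line, and this deviation may be unbounded. We recover information at unit distance where the path touches a parabola. From now on, $\gamma$ is the function of Section \ref{S:mon} for $\ell=x$.

\begin{definition}
A sequence of copies $u_n$ of $u$, with $L\to\infty$ and $0\le\ep_n\to0$, is a \emph{contact sequence} if the $u_n$ are defined for $|t|\le2L$, $x(0)+K\lam(0)=y(0)=0$, and
\begin{equation}\label{contact}
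\gamma(t)\le t+\ep_nt^2/L\quad\text{for }|t|\le2L,\qquad\int_{T_-}^{-2L}|\gamma|^{-3}dt\lesssim L^{-2}.
\end{equation}
\end{definition}

For a contact sequence, $\lam(0)\approx1$. Indeed, $x'(0)+K\lam'(0)=1$, so $\lam(0)\lesssim1$ by \eqref{mod}. Suppose that $\lam_0=\lam(0)\le1$. For $0\le t\le\lam_0$ we have $x(t)+K\lam(t)\le2\lam_0$. Since $K\ge2C_1$, Lemma \ref{L:drift} gives first $\lam\lesssim\lam_0$ on this interval, and then $\int_0^{\lam_0}\lam^{-2}dt\lesssim\lam_0$. Hence $\lam_0\gtrsim1$.

By \eqref{contact} and Proposition \ref{P:ext}(i), there are $R_0,\delta>0$ such that
\begin{equation}\label{right}
\|u_n(t)\|_{H^k(x>t+\ep_nt^2/L+R)}\lesssim_ke^{-\delta R},\qquad|t|\le L,\quad R_0\le R\le2L .
\end{equation}
Given $v=(1,\kappa)$, put
$$\tilde u_n(t,z)=u_n(t,z+vt+(R_0,0)),\qquad f_n=\chi_0(t/L)\,\chi(x-\ep_nt^2/L)\,\tilde u_n .$$
Here $\chi$ increases from $0$ to $1$ on $[0,1]$, and $\chi_0\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. The function $f=f_n$ is supported in $x\ge0$. It is bounded in every $H^k$, together with its time derivatives. For $|t|\le L/2$ it satisfies
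$$\cL f=-\partial_x(f^3)+\cE,$$
where $\cE$ obeys the same bounds and is supported in $0\le x\le1+\ep_nt^2/L$.

We call the sequence \emph{thin} if, for some $\kappa$ and $\kappa'$ and all $\eta,\ep,B>0$, there is $c>0$ such that
\begin{equation}\label{thin}
\|f^{>\eta}(t,x,\cdot)\|_{L^2(|y-\kappa'x|>\ep x)}\le e^{o(L)-Bx}\qquad\text{for }x\ge0,\ |t|+x\le cL .
\end{equation}

\begin{proposition}\label{P:non}
If $u$ admits a thin contact sequence, then a limit of $u$ is a solitary wave.
\end{proposition}

\begin{proof}
\textbf{Step 1. Decay up to moderate factors.}
Say that $h$ \emph{has rate $a$} if, for each $a'<a$, $\|h(t,x,\cdot)\|_{L^2_y}\le e^{o(L)-a'x}$ on $|t|+|x|\le cL$ for some $c>0$. By \eqref{right}, $f$ and its projections have rate $\delta$. We claim that the functions $f^{>\eta}$ have every rate. If they all have rate $a$, then by \eqref{filt} all $\cL f^{>\eta}$ have rate $a+2\delta$. So it suffices to show that $f^{>\eta}$ has rate $a\geq\delta$ whenever $\cL f^{>\eta}$ does.

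Cut $f^{>\eta}$ off at $|t|\approx c'L$ and at $x\approx c'L$. Take the Fourier transform in $y$, with dual variable $\xi_2$, and restrict to $|\xi_2|\ge a$. For $0\le b\le a$, the free flow conjugated by $e^{bx}$ has norm at most $e^{-bt}$, because
$$b(b^2-3\xi_1^2-\xi_2^2-1)\le-b.$$
Apply Duhamel's formula. Use $b=a'$ for the term $\cL f^{>\eta}$, $b=\delta/2$ for the error of the time cutoff, and $b=0$ for the error of the space cutoff. Both errors give negligible contributions on $|t|+x\le cL$. Thus the part of $f^{>\eta}$ with $|\xi_2|\ge a$ has rate $a$.

Nazarov's uncertainty inequality \cite{Na} gives, for $\phi\in L^2(\R)$,
$$\|\phi\|_2\le Ce^{CaR}\big(\|\widehat\phi\|_{L^2(|\xi_2|\ge a)}+\|\phi\|_{L^2(|y-y_0|>R)}\big).$$
Apply it with $y_0=\kappa'x$ and $R=\ep x$, and use \eqref{thin} with $B=a$. We see that $f^{>\eta}$ has rate $a-Ca\ep$ for every $\ep>0$. The claim follows.

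\smallskip
\noindent\textbf{Step 2. Uniform decay.}
Fix $m\in(\frac12,1]$. Say that $h$ is \emph{$a$-bounded} if, for some $c>0$ and some $\ep_n'\to0$,
$$\sup_n\big\|\la t\ra^{-m}e^{ax-\ep_n't^2/L}h\big\|_{L^2(|t|,|x|\le cL,\ y\in\R)}<\infty .$$
The projections preserve this property, thanks to the Gaussian factor in their kernel. The error $\cE$ is $a$-bounded for every $a$. By \eqref{right}, $f^{>\eta}$ and $\nabla f^{>\eta}$ are $\delta/2$-bounded, and $|f|+|\nabla f|\lesssim e^{-\delta x+\delta\ep_nt^2/L}$ for $x\le L$.

Suppose that $f^{>\eta}$ and $\nabla f^{>\eta}$ are $a$-bounded for all $\eta$. By \eqref{filt}, all $\cL f^{>\eta}$ are $(a+2\delta)$-bounded. Cut $f^{>\eta}$ off at $|t|\approx cL$ and $x\approx cL$, where $c\le\delta/4$ is small. Apply Lemma \ref{L:carl} with the weight \eqref{phi}, taking $a+\frac32\delta$ for $a$ and $\ep_n'$ for $\ep$. The error of the space cutoff is negligible by Step 1. The error of the time cutoff is at most $e^{o(L)-c'\ep_n'L}$, again by Step 1. It is bounded if $\ep_n'$ tends to zero slowly enough. Hence $f^{>\eta}$ and $\nabla f^{>\eta}$ are $(a+\delta)$-bounded. By induction, they are $a$-bounded for every $a$.

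\smallskip
\noindent\textbf{Step 3. The limit.}
Since $\lam(0)\approx1$, a subsequence of $u_n(0)$ converges in $L^2$. So $\tilde u_n$ converges, on an interval $|t|\le\tau$, to a limit $U$ of $u$ written in the moving frame. Also $f_n\to f$ in $C^\infty_{\rm loc}(\R^3)$, and $f=\chi(x)U$ for $|t|\le\tau$. For all $t\in\R$,
$$\cL f=g:=-\partial_x(f^3)+\cE,\qquad\supp\cE\subset\{0\le x\le1\},\qquad\|f(t)\|_{H^k(x>R)}\lesssim_ke^{-\delta R}.$$
Write $\|h\|_{a,m}=\|\la t\ra^{-m}e^{ax}h\|_{L^2(\R^3)}$. Let the projections now be those with $L=\infty$. By Step 2 and interpolation, $f^{>\eta}$ and all its derivatives have finite norm $\|\cdot\|_{a,m}$, for all $a,\eta>0$ and $m>\frac12$.

We claim that the same holds for $w=f_t$. Suppose that $w$ and its derivatives have finite norms $\|\cdot\|_{a',m}$ for all $0\le a'<a$ and $m>\frac12$. This is true for $a=\delta$. Then $g_t=-3\partial_x(f^2w)+\cE_t$ has the same property with $a+2\delta$. For $\eta\le1$,
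$$
\|g_t^{\le\eta}\|_{0,m}\lesssim\eta,\qquad\|g_t^{\le\eta}\|_{a',m}\lesssim\eta^{1/2-m}\quad(a'<a+2\delta).
$$
The first bound holds because $g$ is bounded in $L^\infty_tL^2_z$. The second follows from the Cauchy-Schwarz inequality for $|t|\le1/\eta$, and from the slow variation of the weight for $|t|\ge1/\eta$. By H\"older's inequality, $\|g_t^{\le\eta}\|_{a+\delta,m}$ is bounded as $\eta\to0$, if $m$ is close to $\frac12$.

Now apply Lemma \ref{L:carl} to $w^{>\eta}$, with the weight \eqref{phi} for $L=\infty$. Cutoffs are removed using the finiteness of the norms of $w^{>\eta}$. We find that $\|w^{>\eta}\|_{a+\delta/2,m}$ is bounded as $\eta\to0$. Since $w^{\le\eta}=O(\eta)$, we have $w^{>\eta}\to w$. So $w$ has the property with $a+\delta/2$, and the claim follows by induction.

\smallskip
\noindent\textbf{Step 4. Conclusion.}
We have $|\cL w|\lesssim e^{-2\delta x}(|w|+|w_x|)+|\cE_t|$. Apply Lemma \ref{L:carl} to $w$, with the weight \eqref{phi} for $m=1$, $L=\infty$ and $a$ large. The first term is absorbed, and the second is $O(e^a)$ in norm. Letting $a\to\infty$ gives $w=0$ for $x>1$.

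Thus $U_t=0$ for $x>1$ and $|t|\le\tau$. By Lemma \ref{L:smooth}, $U$ is smooth on every half-plane $x>-R$. Since $\cL U_t+\partial_x(3U^2U_t)=0$, Corollary \ref{C:uc} gives $U_t=0$ near $t=0$. Hence $W(z-vt)$ solves \eqref{ZK}, where $W=U(0)$. By Proposition \ref{P:ext} and Lemma \ref{L:smooth}, $W$ is smooth and decays exponentially.

It remains to show that $\kappa=0$, which follows from a Pohozaev identity as in \cite{CMPS}. The function $\phi=\Delta W-W+W^3$ satisfies $\phi_x=\kappa W_y$. By rotation invariance, $\int\phi\,(xW_y-yW_x)=0$. Multiplying this by $\kappa$ and integrating by parts, we get
$$\int\phi^2+\kappa^2\int W^2=0.$$
So $\kappa=0$, $\phi=0$, and $W$ is a solitary wave.
\end{proof}

\section{Proof of the rigidity theorem}\label{S:rig}

By Proposition \ref{P:non}, it suffices to construct a thin contact sequence. We start from the copies given by Proposition \ref{P:scale}. After a reflection in $y$, we may assume $\kappa=\theta_2/\theta_1\le0$. In both cases below we take $v=(1,\kappa)$. By \eqref{lamS},
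\begin{equation}\label{lamL}
\lam(s)\lesssim L^{-2/3}(L+|s|).
\end{equation}

\smallskip
\noindent\textbf{Case 1. The measure $\nu$ is not singular.}
Then $\nu$ has a derivative $m\in(0,\infty)$ at some point $\sigma_*$. Move the base point to $s=\sigma_*L$, and replace $L$ by $\ep L$, where $\ep\to0$ slowly enough with $n$. We still have $S(0,L)\lesssim L^{-2}$ and \eqref{lamL}. Moreover, for $s=O(L)$,
$$t(s)=ms+o(L),\qquad z(s)=\theta s+o(L).$$
It follows that $S(s,R)\lesssim R^{-2}$ for $s=O(L)$ and $d\le R\le L$, with some $d=o(L)$ which tends to infinity.

Let $t_n$ maximize
$$x(t)+K\lam(t)-\theta_1t/m-\ep_nt^2/L\qquad\text{on }|t|\le4L.$$
If $\ep_n\to0$ slowly, then $t_n=o(L)$. Move the origin to the point of contact. Rescale by a bounded factor, so that the slope of the parabola there is $1$, and replace $L$ by a small constant multiple. Earlier times are controlled by Lemma \ref{L:drift} and \eqref{lamL}, which give $\gamma\le-c|s|$ for $t\le-2L$. Thus \eqref{contact} holds. In addition, $z(t)=vt+o(L)$ for $|t|\le L$.

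By Proposition \ref{P:ext}(ii), the function
$$h=\chi_0(t/L)\,\chi(|z|/d-1)\,\tilde u_n$$
satisfies the hypotheses of Proposition \ref{P:lin}, after enlarging $d=o(L)$. It is negligible in $L^2(|z|\ge cL)$ for each $c>0$, and it coincides with $f$ for $x\ge o(L)$. Since \eqref{thin} is trivial for $x\le o(L)$, Proposition \ref{P:lin} gives \eqref{thin} with $\kappa'=-1/\sqrt3$.

\smallskip
\noindent\textbf{Case 2. The measure $\nu$ is singular.}
Its derivative is then zero at Lebesgue almost every point, and infinite at some $\sigma_*\in[-1,1]$.

We first show that the tail is thin in the transverse direction. Choose $\sigma_1\in(-4,-3)$ and $\sigma_2\in(3,4)$ at which the derivative is zero, and let $t_i=t(\sigma_iL)$. Put $\zeta=y-\kappa x$. There is $d$, with $L^{2/3}\le d=o(L)$, such that $|\zeta(z(s))|\le d$ for $|s|\le4L$ and
$$S(\sigma_iL,R)\lesssim R^{-2}\qquad\text{for }d\le R\le L .$$
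For all $|s|\le4L$ and $R\le L$ we have $S(s,R)\lesssim L/R^3$. By Proposition \ref{P:ext}(ii), there is $a_0>0$ with the following properties.
\begin{itemize}
\item On $[t_1,t_2]$, $u$ and its derivatives are $O(e^{-c\sqrt L})$ on $|\zeta|\ge2d$ and $O(e^{-3a_0L})$ on $|\zeta|\ge L$, in $L^2$ and in $L^\infty$.
\item At the times $t_1$ and $t_2$, $\|u\|_{L^2(|\zeta|>R)}\lesssim e^{-3a_0R}$ for $2d\le R\le L$.
\end{itemize}
Multiply $u$ by a cutoff equal to $1$ on $3d\le\pm\zeta\le L$ and supported in $2d\le\pm\zeta\le2L$. Apply Lemma \ref{L:kpv} with the weight $e^{\pm a_0\zeta}$, noting that $t_2-t_1\lesssim L$. We get
\begin{equation}\label{trans}
\|u(t)\|_{L^2(|\zeta|>R)}\lesssim e^{a_0(3d-R)},\qquad0\le R\le L,\quad t_1\le t\le t_2 .
\end{equation}
For $t\le t(-3L)$, Lemma \ref{L:drift} and \eqref{lamL} give
\begin{equation}\label{past}
\gamma\le-\tfrac52\theta_1L-c\,(|s|-3L).
\end{equation}
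By Proposition \ref{P:ext}(i), after decreasing $a_0$, the bound \eqref{trans} therefore holds also for $t\le t_1$, provided the norm is restricted to $x>-2\theta_1L$.

Next we find contact points with a small slope $\mu>0$. Choose $r\le\frac14$ such that $m=\nu((\sigma_*-r,\sigma_*+r))$ satisfies $\mu m>8\theta_1r$. Let $t^\pm=t((\sigma_*\pm r)L)$, so that $t^+-t^-\ge mL-o(L)$. Let $t_0$ maximize
$$\Gamma(t)=x(t)+K\lam(t)-\mu t\qquad\text{on }[t(-3L),t^+].$$
For $t\ge t^+-mL/2$,
$$\Gamma(t)-\Gamma(t^-)\le2\theta_1rL-\mu mL/2+o(L)<0.$$
For $s\le-\frac32L$ and small $\mu$,
$$\Gamma(t)-\Gamma(t^-)\le-\theta_1L/4+C\mu L+o(L)<0.$$
Hence $t_0\le t^+-mL/2$, and $x_0:=x(t_0)+K\lam(t_0)\ge-\frac32\theta_1L-o(L)$. Put $\tau=mL/4$. For $|t-t_0|\le2\tau$, the line $x_0+\mu(t-t_0)$ lies to the right of $-2\theta_1L$. By maximality and \eqref{past},
$$
\gamma(t)\le x_0+\mu(t-t_0)\quad\text{for }|t-t_0|\le2\tau,\qquad\int_{T_-}^{t_0-2\tau}\frac{dt}{(x_0-\gamma)^3}\lesssim\frac1{\mu^3\tau^2}+\frac1{L^2}.
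$$

Move the origin to $(t_0,x_0,y(t_0))$; this changes $\zeta$ by $o(L)$. Rescale so that the slope $\mu$ becomes $1$. We obtain \eqref{contact} with $\ep_n=0$ and with $L'=\mu^{3/2}\tau$ in place of $L$. The rate $a_0$ in \eqref{trans} becomes $a_0\mu^{-1/2}$. Now let $\mu\to0$ with $n$, so slowly that $L'\to\infty$ and $d=o(L')$. The function $\zeta$ is unchanged by passing to the frame of velocity $v$. Hence, for every $B$,
$$\|f(t)\|_{L^2(|y-\kappa x|>R)}\le e^{o(L')-BR},\qquad0\le R\le L',\quad t\in\R .$$
The same bound holds for $f^{>\eta}$. Since all derivatives are bounded, \eqref{thin} follows with $\kappa'=\kappa$. This proves Theorem \ref{T:rig}. \qed

\section{Soliton resolution for the critical ZK equation}\label{S:main}

We use the profile decomposition for translations \cite{HK}. A bounded sequence $f_n$ in $H^1(\R^2)$ has a subsequence with at most countably many nonzero \emph{profiles} $\phi^j$, the weak limits of $f_n(\cdot+z_n^j)$. Here $|z_n^j-z_n^k|\to\infty$ for $j\ne k$, and every nonzero weak limit of translates of $f_n$ is a translate of a profile. The remainder after subtracting $J$ profiles tends to zero in $L^4$ as $n\to\infty$ and then $J\to\infty$. In particular,
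$$\|f_n\|_4^4\to\sum_j\|\phi^j\|_4^4,\qquad\sum_jM[\phi^j]\le\liminf M[f_n],\qquad\sum_jE[\phi^j]\le\liminf E[f_n].$$

\begin{proof}[Proof of Theorem \ref{T:main}]
Call $f_n=\lam_nu(t_n,\lam_n\cdot)$ \emph{admissible} if $\lam_n=\|u(t_n)\|_4^{-2}\to0$ and the sequence has a profile decomposition. Such sequences exist because $u$ blows up. They satisfy $t_n\to T$, $\|f_n\|_4=1$ and $E[f_n]\to0$, so $\|\nabla f_n\|_2^2\to\frac12$. Define
$$\Theta=\sum_jM[\phi^j]^2,\qquad\Theta_R(f)=\iint_{|z-z'|<R}f(z)^2f(z')^2\,dz\,dz' .$$
The functional $\Theta_R$ is continuous on $L^4$. Thus $\Theta_R(f_n)\to\sum_j\Theta_R(\phi^j)$, and $\Theta=\sup_R\lim_n\Theta_R(f_n)$.

Suppose that we are given admissible sequences indexed by $k$, with profiles $\phi^{k,j}$. A diagonal choice produces an admissible sequence with
\begin{equation}\label{diag}
\Theta\le\sup_R\,\liminf_{k\to\infty}\sum_j\Theta_R(\phi^{k,j}).
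\end{equation}
If $\phi^{k,1},\dots,\phi^{k,J}$ converge in $L^2$, after translations, to nonzero limits, we can arrange that these $J$ limits are among its profiles. By \eqref{diag}, $\Theta$ attains its infimum. By \eqref{GN}, a solitary wave has mass at least $M[Q]$. So, among the minimizers, we can choose one with the largest number of profiles that are solitary waves.

Let $U^j$ be the solution with initial data $\phi^j$, and put $\mu(\tau)=(\sum_j\|U^j(\tau)\|_4^4)^{-1/2}$. For small $|\tau|$, weak continuity in both time directions shows that the profiles of $\lam_nu(t_n+\lam_n^3\tau,\lam_n\cdot)$ are exactly the $U^j(\tau)$. Hence the functions
$$\phi^j_\tau=\mu(\tau)\,U^j(\tau,\mu(\tau)\,\cdot)$$
are the profiles of an admissible sequence. It has the same value of $\Theta$, by conservation of mass. Repeating this in time steps $c\mu^3$, we extend the statement to a maximal interval $I$. At a finite endpoint of $I$ we have $\mu\to0$.

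We claim that, for each $j$, the set $\{\phi^j_\tau:\tau\in I\}$ is precompact in $L^2$ modulo translations. It is bounded in $H^1$. If the claim failed, there would be $\ep>0$ and times $\tau_k$ at which every disc of radius $k$ misses at least $\ep$ of the mass of $\phi^j_{\tau_k}$. Then
$$\Theta_k(\phi^j_{\tau_k})\le M[\phi^j]\,(M[\phi^j]-\ep),$$
and \eqref{diag} would contradict minimality. It follows that $\|U^j\|_4^{-2}\approx\mu$. So each $U^j$ has maximal interval $I$ and is almost periodic with scale $\mu$.

Suppose that some profiles are not solitary waves. Their energies have a nonpositive sum, so one of them, say $\phi^1$, has $E[\phi^1]\le0$. By Theorem \ref{T:rig}, there are times $\tau_k$ such that translates of $\phi^1_{\tau_k}$ converge to a solitary wave. If $\phi^j$ is a solitary wave, then so is $\phi^j_{\tau_k}$, and by the claim a subsequence of its translates converges to a solitary wave. The diagonal sequence is then a minimizer with one more solitary wave among its profiles. This contradicts our choice.

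Hence all profiles are solitary waves $W_1,\dots,W_J$, and $1\le J\le M[u]/M[Q]$. The remainder $\tilde r_n=f_n-\sum_jW_j(\cdot-z_n^j)$ tends to zero in $L^4$. Therefore
$$0=\lim E[f_n]=\sum_jE[W_j]+\tfrac12\lim\|\nabla\tilde r_n\|_2^2=\tfrac12\lim\|\nabla\tilde r_n\|_2^2 .$$
The masses decouple by weak convergence. Undoing the scaling proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Q}]
Clearly $J=1$. After rescaling, $W=W_1$ solves \eqref{ell} with $c=1$, and $\|\nabla W\|_2^2=M[W]$. Suppose that both parts $W_\pm$ are nonzero. Testing \eqref{ell} against them and using \eqref{GN}, we get
$$\|\nabla W_\pm\|_2^2+M[W_\pm]=\int W_\pm^4\le\frac{2M[W_\pm]\,\|\nabla W_\pm\|_2^2}{M[Q]}\le\frac{\big(\|\nabla W_\pm\|_2^2+M[W_\pm]\big)^2}{2M[Q]} .$$
Thus $\|\nabla W_\pm\|_2^2+M[W_\pm]\ge2M[Q]$. Adding the two inequalities gives $M[W]\ge2M[Q]$, which is excluded. So $W$ has one sign, and it is a translate of $\pm Q$ by \cite{GNN,Kw}.
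\end{proof}

\end{document}
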